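# Instance optimality of adaptive primal dual and least squares mixed finite element methods for indefinite advection–diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the primal dual mixed method of Burman and He, and the first order system least squares method, for advection–diffusion problems that are well posed but need not be coercive. The mesh is adapted by bisecting the elements on which the built-in residual of the method is largest. We prove that the error decays geometrically from the first step on, for every bulk parameter and however coarse the initial mesh is. For bulk parameters below a threshold we prove instance optimality: up to constants, every computed solution is as accurate as the best discontinuous approximation on any bisection partition of proportional size. The results hold in two and three dimensions and for all polynomial degrees. In the last section we show that the standard adaptive Galerkin method with Dörfler marking is instance optimal as well.

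**Key words.** Advection–diffusion, primal dual method, least squares method, adaptivity, instance optimality

**AMS subject classifications.** 65N30, 65N50

## 1. Introduction

For an indefinite advection–diffusion problem the Galerkin method is guaranteed to be stable only on sufficiently fine meshes. Methods based on minimization avoid this restriction. The first order system least squares method [8] minimizes the residuals of the constitutive law and of the conservation law. The primal dual method of Burman and He [7] minimizes the first residual with the second equation as a constraint, which makes the flux locally conservative; see also [1]. In both methods the computed residual is an a posteriori error estimator.

The convergence rates in [7] concern smooth solutions on quasi uniform meshes, and the experiments there show the usual loss of order at a reentrant corner. This raises the question whether refining where the residual is largest recovers the best possible accuracy. For least squares methods this strategy has been in use at least since [2].

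The theory of adaptive methods was built for a different kind of estimator, in which residuals are weighted by powers of the mesh size. Convergence of bulk marking goes back to Dörfler [16]. Optimal algebraic rates were obtained in [4, 26, 13] and put in axiomatic form in [9]; see [19] for a recent result that includes the algebraic solver. For indefinite problems the estimates either start from an unspecified iteration [3] or assume uniform discrete inf-sup stability [18]. In all of these works a marked indicator shrinks under refinement because its weight does.

The built-in residual has no such weight. It may also be large on an element only because of errors committed elsewhere, and refining that element then gains nothing. Optimal rates for least squares methods were therefore proved with replacement estimators of weighted type [11, 10]. For the built-in estimator, convergence without a rate was shown in [20, 21]. Linear convergence was shown in [12] for the lowest order discretization of the planar Poisson problem with piecewise constant data, a fine initial mesh and a large bulk parameter. Optimality arguments, however, need a small bulk parameter. As far as we know, optimal rates for this algorithm have remained open even for the Poisson problem; see the review [6].

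Instance optimality is stronger than rate optimality, since it compares each computed mesh with the best mesh of proportional size. Diening, Kreuzer and Stevenson [15] proved it for the planar Poisson problem and a modified maximum marking strategy. The extensions [25, 23] are also two dimensional and use that strategy.

### 1.1. Main results

Let $E_\ell$ be the error on the $\ell$th mesh $\mathcal T_\ell$ produced by bulk marking with the built-in residual. For every bulk parameter $\theta\in(0,1]$ we prove (Theorem 4.5)
$$E_{\ell+j}\le Cq^jE_\ell\qquad\text{for all }\ell,j\ge0,\quad\text{with } q<1.$$
For $\theta\le\theta_*$ we prove (Theorem 4.7)
$$E_\ell\le C\min\{e(\mathcal P):\ \#\mathcal P-\#\mathcal T_0\le c\,(\#\mathcal T_\ell-\#\mathcal T_0)\}.$$
Here $\mathcal P$ runs through all bisection partitions, with hanging nodes allowed, and $e(\mathcal P)$ is the error of the best elementwise approximation of the exact solution. Optimal rates follow, also with respect to the cumulative number of elements. For the primal dual method the source is any function in $L^2$. For the least squares method it is piecewise analytic, and some such restriction is necessary (Remark 4.9).

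Two arguments are new. The first shows that many small indicators cannot be the cause of a few large ones. It rests on a regularity estimate in a space $W^{s,\tau}$ that scales like $L^2$, and it replaces the reduction of the mesh size weights. Sparsity estimates of this kind are familiar from adaptive wavelet methods [14]. The second argument charges the elements marked in each step to bisections of the competing partition that the algorithm itself performs soon afterwards. It combines Stevenson's comparison with a minimal marked set [26] and the localization of best approximation errors [28, 17]. Intersecting two refinements is also the idea behind the lower diamond estimate of [15].

The constants depend on the coefficients and are not claimed to be uniform in the Péclet number. We treat Dirichlet conditions and assume that the discrete systems are solved exactly.

Section 2 states the model problem. Section 3 introduces the two methods and the adaptive algorithm, and relates the residual to the error. Linear convergence and instance optimality are proved in Section 4. Section 5 treats the standard Galerkin method.

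## 2. The Model Problem

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz polyhedron with a conforming simplicial mesh $\mathcal T_0$. We consider
$$\nabla\cdot(\boldsymbol\beta u-A\nabla u)+\mu u=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\tag{2.1}$$
with $f\in L^2(\Omega)$. A function is called *piecewise analytic* if its restriction to each element of $\mathcal T_0$ extends analytically to a neighbourhood of the closed element. We assume that $A$, $\boldsymbol\beta$ and $\mu$ are piecewise analytic and that $A$ is symmetric and uniformly positive definite. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$, and $\|\cdot\|_S$ for the $L^2$ norm on a set $S$ or on the union of a set $S$ of elements. Put
$$a(v,\varphi):=(A\nabla v-\boldsymbol\beta v,\nabla\varphi)+(\mu v,\varphi).$$

**Assumption 2.1.** If $v\in H^1_0(\Omega)$ and $a(v,\varphi)=0$ for all $\varphi\in H^1_0(\Omega)$, then $v=0$.

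No sign condition is imposed. By the Fredholm alternative, $v\mapsto a(v,\cdot)$ is an isomorphism from $H^1_0(\Omega)$ onto $H^{-1}(\Omega)$.

For $W=(v,\boldsymbol q)\in\mathbb X:=H^1_0(\Omega)\times H(\mathrm{div},\Omega)$ define
$$BW:=\boldsymbol\beta v-A\nabla v-\boldsymbol q,\qquad DW:=\nabla\cdot\boldsymbol q+\mu v,\qquad \mathcal LW:=(BW,DW).$$
The equation $\mathcal LW=(\boldsymbol g,\zeta)$ is equivalent to
$$a(v,\varphi)=(\zeta,\varphi)-(\boldsymbol g,\nabla\varphi)\quad\forall\varphi\in H^1_0(\Omega),\qquad \boldsymbol q=\boldsymbol\beta v-A\nabla v-\boldsymbol g.\tag{2.2}$$
Hence $\mathcal L:\mathbb X\to L^2(\Omega)^{d+1}$ is an isomorphism. The solution of (2.1) and its flux form the pair $U=(u,\boldsymbol p)$ with $\mathcal LU=(0,f)$.

## 3. The Mixed Finite Element Framework

### 3.1. Some preliminary results

We refine by newest vertex bisection as described in [27] and assume the matching condition on $\mathcal T_0$ stated there. This condition is combinatorial and does not restrict the mesh size. Let $\mathcal F$ be the set of all simplices obtainable from $\mathcal T_0$ by bisection. They are uniformly shape regular, and we set $h_K:=|K|^{1/d}$.

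A *partition* is the result of finitely many bisections of $\mathcal T_0$, and a *mesh* is a conforming partition. We write $\mathcal T\le\mathcal T'$ if $\mathcal T'$ refines $\mathcal T$, and $K'\sim K$ if two elements of a mesh touch or coincide. If each $\mathcal T_{j+1}$ is the coarsest mesh in which the elements of a set $\mathcal M_j\subset\mathcal T_j$ are bisected, then [4, 27]
$$\#\mathcal T_\ell-\#\mathcal T_0\le C_{\rm cl}\sum_{j<\ell}\#\mathcal M_j.\tag{3.1}$$
The symbol $\lesssim$ hides constants that do not depend on the meshes or on the iteration index.

Fix $k\ge1$ and $l\ge0$. On a mesh $\mathcal T$ let $V_{\mathcal T}\subset H^1_0(\Omega)$ be the Lagrange space of degree $k$, let $RT_{\mathcal T}$ be the Raviart–Thomas space of index $l$, and let $X_{\mathcal T}$ be the space of piecewise polynomials of degree $l$, with $L^2$ projection $\pi_{\mathcal T}$. Put $\mathbb X_{\mathcal T}:=V_{\mathcal T}\times RT_{\mathcal T}$.

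We use two interpolation operators. By [28] there is $I_{\mathcal T}:H^1_0(\Omega)\to V_{\mathcal T}$ with
$$h_K^{-2}\|v-I_{\mathcal T}v\|_K^2+\|\nabla(v-I_{\mathcal T}v)\|_K^2\lesssim\sum_{K'\sim K}\min_{\varphi\in\mathbb P_k}\|\nabla(v-\varphi)\|_{K'}^2.\tag{3.2}$$
One such operator is the nodal average of the elementwise minimizers, normalized to have the same element means as $v$. Their jumps and boundary values are controlled by the trace and Poincaré inequalities. By [17] there is $P_{\mathcal T}:H(\mathrm{div},\Omega)\to RT_{\mathcal T}$ with $\nabla\cdot P_{\mathcal T}\boldsymbol q=\pi_{\mathcal T}\nabla\cdot\boldsymbol q$ and
$$\|\boldsymbol q-P_{\mathcal T}\boldsymbol q\|_K^2\lesssim\sum_{K'\sim K}\Big(\min_{\boldsymbol\psi\in RT_l(K')}\|\boldsymbol q-\boldsymbol\psi\|_{K'}^2+h_{K'}^2\|(1-\pi_{\mathcal T})\nabla\cdot\boldsymbol q\|_{K'}^2\Big).\tag{3.3}$$

The polynomial inverse inequality extends to analytic functions as follows.

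**Lemma 3.1 (Inverse inequality).** *Let $K_0\in\mathcal T_0$ and let $\mathcal V$ be a finite dimensional space of vector valued functions that are analytic on a connected neighbourhood of $K_0$. For all $g\in\mathcal V$ and all $K\in\mathcal F$ with $K\subset K_0$,*
$$\|g\|_{L^\infty(K)}+h_K\|\nabla g\|_{L^\infty(K)}\lesssim|K|^{-1/2}\|g\|_K.\tag{3.4}$$

*Proof.* For each $x\in K_0$ there is an $N\ge1$ such that the derivatives of order at most $N$ at $x$ determine $g\in\mathcal V$. This property is open in $x$. By compactness one $N$ serves for all $x\in K_0$, and $\|g\|_{C^{N+1}(K_0)}\lesssim\max_{|\alpha|\le N}|\partial^\alpha g(x)|$.

Let $g_N$ be the Taylor polynomial of degree $N$ at a point of $K$. Scaling gives $h_K^N\|g\|_{C^{N+1}(K_0)}\lesssim|K|^{-1/2}\|g_N\|_K$. Therefore
$$\|g-g_N\|_{L^\infty(K)}+h_K\|\nabla(g-g_N)\|_{L^\infty(K)}\lesssim h_K|K|^{-1/2}\|g_N\|_K.$$
For small $h_K$, (3.4) follows from the same inequality for $g_N$. Finitely many $K$ remain, and for each of them $\|\cdot\|_K$ is a norm on $\mathcal V$. ∎

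### 3.2. The finite element methods

Both methods produce $U_{\mathcal T}=(u_{\mathcal T},\boldsymbol p_{\mathcal T})\in\mathbb X_{\mathcal T}$ and a scalar function $z_{\mathcal T}$. We set
$$\boldsymbol r_{\mathcal T}:=BU_{\mathcal T},\qquad R_{\mathcal T}:=(\boldsymbol r_{\mathcal T},z_{\mathcal T}).$$

**(PD) The primal dual method of [7].** Let $l=k$, let $\mu$ be constant on each element of $\mathcal T_0$, and let $f\in L^2(\Omega)$. Find $(U_{\mathcal T},z_{\mathcal T})\in\mathbb X_{\mathcal T}\times X_{\mathcal T}$ such that
$$(BU_{\mathcal T},BW)+(z_{\mathcal T},DW)=0,\qquad(DU_{\mathcal T},x)=(f,x)$$
for all $(W,x)\in\mathbb X_{\mathcal T}\times X_{\mathcal T}$. Put $\gamma:=0$ and $f_{\mathcal T}:=\pi_{\mathcal T}f$.

**(LS) The least squares method.** Let $k\ge1$ and $l\ge0$ be arbitrary and let $f$ be piecewise analytic. Let $U_{\mathcal T}$ minimize $\|BW\|^2+\|DW-f\|^2$ over $\mathbb X_{\mathcal T}$. Put $z_{\mathcal T}:=DU_{\mathcal T}-f$, $\gamma:=1$ and $f_{\mathcal T}:=f$.

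In both cases
$$(R_{\mathcal T},\mathcal LW)=0\quad\forall W\in\mathbb X_{\mathcal T},\qquad DU_{\mathcal T}=f_{\mathcal T}+\gamma z_{\mathcal T},\qquad(z_{\mathcal T},f-f_{\mathcal T})=0.\tag{3.5}$$
The indicators are
$$\eta_{\mathcal T}(K)^2:=\|R_{\mathcal T}\|_K^2+\mathrm{osc}_{\mathcal T}(K)^2,\qquad\mathrm{osc}_{\mathcal T}(K):=h_K\|f-f_{\mathcal T}\|_K.\tag{3.6}$$
For a set $\mathcal S$ of elements, $\eta_{\mathcal T}(\mathcal S)^2$ denotes the sum of the squared indicators, and $\eta_{\mathcal T}:=\eta_{\mathcal T}(\mathcal T)$. The same convention applies to other local quantities. For (LS), $\eta_{\mathcal T}(K)^2$ is exactly the least squares functional on $K$. For (PD) it consists of the two residuals in the a posteriori bound of [7] and the multiplier.

On each element, $R_{\mathcal T}$ lies in a finite dimensional space of analytic functions that depends only on the ancestor of that element in $\mathcal T_0$. Let $\mathbb Y_{\mathcal T}$ be the space of all functions with this elementwise property. Its members satisfy (3.4). For (LS) the constant in (3.4) depends on $f$, but only through its degree if $f$ is piecewise polynomial. For (PD) no constant below depends on $f$.

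**Adaptive algorithm.** Fix $\theta\in(0,1]$. For $\ell=0,1,\dots$:

1. Solve (PD) or (LS) on $\mathcal T_\ell$.
2. Order the elements by decreasing indicator. Let $\mathcal M_\ell$ be the shortest initial segment with $\eta_\ell(\mathcal M_\ell)^2\ge\theta\eta_\ell^2$.
3. Let $\mathcal T_{\ell+1}$ be the coarsest mesh in which all elements of $\mathcal M_\ell$ are bisected.

The subscript $\ell$ abbreviates $\mathcal T_\ell$. If $\eta_\ell=0$, the sequence becomes stationary. The set $\mathcal M_\ell$ has minimal cardinality among all sets satisfying the bulk criterion, and no unmarked indicator exceeds a marked one.

### 3.3. Approximation, continuity and stability

The error is measured by
$$E_{\mathcal T}^2:=\|u-u_{\mathcal T}\|_{H^1(\Omega)}^2+\|\boldsymbol p-\boldsymbol p_{\mathcal T}\|^2+\sum_{K\in\mathcal T}h_K^{2-2\gamma}\|\nabla\cdot(\boldsymbol p-\boldsymbol p_{\mathcal T})\|_K^2.$$
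For $K\in\mathcal F$ and $W=(v,\boldsymbol q)\in\mathbb X$ define the local best error by
$$e_K(W)^2:=\min_{\varphi\in\mathbb P_k}\|\nabla(v-\varphi)\|_K^2+\min_{\boldsymbol\psi\in RT_l(K)}\|\boldsymbol q-\boldsymbol\psi\|_K^2+h_K^{2-2\gamma}\min_{\chi\in\mathbb P_l}\|\nabla\cdot\boldsymbol q-\chi\|_K^2.$$
On a mesh $\mathcal T$ put $e^+_{\mathcal T}(K;W)^2:=\sum_{K'\sim K}e_{K'}(W)^2$. We omit the argument $W$ when $W=U$, and write $e(\mathcal S)^2:=\sum_{K\in\mathcal S}e_K^2$. The number $e_K$ depends on $K$ but not on the surrounding mesh. If $K'$ and $K''$ are the children of $K$, then
$$e_{K'}^2+e_{K''}^2\le e_K^2.\tag{3.7}$$

**Lemma 3.2 (Continuity).** *For all $W\in\mathbb X$,*
$$|(R_{\mathcal T},\mathcal LW)|\le C_0\sum_{K\in\mathcal T}\|R_{\mathcal T}\|_K\,e^+_{\mathcal T}(K;W).\tag{3.8}$$

*Proof.* By (3.5) we may replace $W$ by $(v-I_{\mathcal T}v,\boldsymbol q-P_{\mathcal T}\boldsymbol q)$. The estimates (3.2) and (3.3) bound all terms except $(z_{\mathcal T},(1-\pi_{\mathcal T})\nabla\cdot\boldsymbol q)$. This term vanishes for (PD). For (LS) it is at most $\sum_K\|z_{\mathcal T}\|_Ke_K(W)$. ∎

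**Lemma 3.3 (The multiplier).** *For (PD) and meshes $\mathcal T\le\mathcal T'$,*
$$\|z_{\mathcal T}\|\lesssim\|\boldsymbol r_{\mathcal T}\|,\qquad\|\pi_{\mathcal T}z_{\mathcal T'}-z_{\mathcal T}\|\lesssim\|\boldsymbol r_{\mathcal T'}-\boldsymbol r_{\mathcal T}\|,\tag{3.9}$$
$$\|z_{\mathcal T'}-\pi_{\mathcal T}z_{\mathcal T'}\|_K\lesssim h_K\|\boldsymbol r_{\mathcal T'}\|_K\qquad\forall K\in\mathcal T.\tag{3.10}$$

*Proof.* Taking $W=(0,\boldsymbol q)$ in (3.5) gives $(z_{\mathcal T},\nabla\cdot\boldsymbol q)=(\boldsymbol r_{\mathcal T},\boldsymbol q)$ for $\boldsymbol q\in RT_{\mathcal T}$. The same holds on $\mathcal T'$. Every $x\in X_{\mathcal T}$ is the divergence of some $\boldsymbol q\in RT_{\mathcal T}$ with $\|\boldsymbol q\|\lesssim\|x\|$. This yields (3.9).

The function $\zeta=(z_{\mathcal T'}-\pi_{\mathcal T}z_{\mathcal T'})1_K\in X_{\mathcal T'}$ has mean zero on $K$. It is therefore the divergence of a field in $H^1_0(K)^d$ whose gradient has norm $\lesssim\|\zeta\|$. The canonical interpolant $\boldsymbol q\in RT_{\mathcal T'}$ of this field is supported in $K$, has divergence $\zeta$, and satisfies $\|\boldsymbol q\|\lesssim h_K\|\zeta\|$. Now $\|\zeta\|^2=(z_{\mathcal T'},\nabla\cdot\boldsymbol q)=(\boldsymbol r_{\mathcal T'},\boldsymbol q)$ gives (3.10). ∎

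**Proposition 3.4 (Error equivalence).** *Both methods have a unique solution on every mesh, and*
$$e(\mathcal T)\le E_{\mathcal T}\lesssim\eta_{\mathcal T}\lesssim e(\mathcal T),\qquad\eta_{\mathcal T}^2\lesssim\sum_{K\in\mathcal T}\eta_{\mathcal T}(K)\,e^+_{\mathcal T}(K).\tag{3.11}$$
*The constants do not depend on $f$. In particular, $\eta_{\mathcal T'}\lesssim\eta_{\mathcal T}$ whenever $\mathcal T\le\mathcal T'$.*

*Proof.* Consider any discrete solution. The inequality $e(\mathcal T)\le E_{\mathcal T}$ is immediate. For $\varphi\in H^1_0(\Omega)$,
$$a(u-u_{\mathcal T},\varphi)=(f-f_{\mathcal T}-\gamma z_{\mathcal T},\varphi)+(\boldsymbol r_{\mathcal T},\nabla\varphi).$$
Since $f-f_{\mathcal T}$ has zero element means, Assumption 2.1 gives $\|u-u_{\mathcal T}\|_{H^1(\Omega)}\lesssim\eta_{\mathcal T}$. The identities
$$\boldsymbol p-\boldsymbol p_{\mathcal T}=\boldsymbol\beta(u-u_{\mathcal T})-A\nabla(u-u_{\mathcal T})+\boldsymbol r_{\mathcal T},\qquad\nabla\cdot(\boldsymbol p-\boldsymbol p_{\mathcal T})=f-f_{\mathcal T}-\gamma z_{\mathcal T}-\mu(u-u_{\mathcal T})$$
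then give $E_{\mathcal T}\lesssim\eta_{\mathcal T}$.

Next, (3.5) and (3.9) imply
$$\|R_{\mathcal T}\|^2\lesssim\|\boldsymbol r_{\mathcal T}\|^2+\gamma\|z_{\mathcal T}\|^2=(R_{\mathcal T},\mathcal L(U_{\mathcal T}-U))=-(R_{\mathcal T},\mathcal LU),$$
and (3.8) applies to the right side. For (PD), the relation $f=\nabla\cdot\boldsymbol p+\mu u$ and the Poincaré inequality give $\mathrm{osc}_{\mathcal T}(K)\lesssim e_K$. Hence $\mathrm{osc}_{\mathcal T}(K)^2\lesssim\eta_{\mathcal T}(K)e_K$. This proves the last inequality in (3.11), and the Cauchy–Schwarz inequality gives $\eta_{\mathcal T}\lesssim e(\mathcal T)$.

For $f=0$ we obtain $U_{\mathcal T}=0$ and $z_{\mathcal T}=0$, so the square linear systems are invertible. The final assertion follows from (3.7). ∎

## 4. Error Estimation for the Adaptive Method

We first show that the changes of the residual from step to step are square summable. We then use elliptic regularity to show that the residual must change substantially within a bounded number of steps. These two facts give linear convergence, from which we derive instance optimality.

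### 4.1. Estimate for the increments of the residual

Define
$$\delta_j^2:=\|R_{j+1}-R_j\|^2+o_j^2,\qquad o_j^2:=\mathrm{osc}_j^2-\mathrm{osc}_{j+1}^2.$$

**Lemma 4.1 (Quasi-orthogonality).** *We have $o_j^2\ge0$ and $\mathrm{osc}_j(\mathcal M_j)\le2o_j$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that*
$$\sum_{j=\ell}^L\delta_j^2\le C_\varepsilon\eta_\ell^2+\varepsilon\sum_{j=\ell}^L\eta_j^2\qquad\text{for all }L\ge\ell.\tag{4.1}$$

*Proof.* For (LS) the oscillation vanishes and $\delta_j^2=\eta_j^2-\eta_{j+1}^2$ by (3.5).

For (PD) let $h_j$ be the mesh size function of $\mathcal T_j$. Elementwise orthogonality gives
$$o_j^2=\|h_j(\pi_{j+1}f-\pi_jf)\|^2+\|(h_j^2-h_{j+1}^2)^{1/2}(f-\pi_{j+1}f)\|^2.$$
On bisected elements $h_j^2-h_{j+1}^2\ge h_j^2/4$, which proves the first two claims. Test (3.5) on $\mathcal T_{j+1}$ with $U_j-U_{j+1}$ and use (3.10):
$$|(\boldsymbol r_{j+1},\boldsymbol r_j-\boldsymbol r_{j+1})|=|(z_{j+1}-\pi_jz_{j+1},\pi_{j+1}f-\pi_jf)|\lesssim\eta_jo_j.$$
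Consequently
$$\|\boldsymbol r_{j+1}-\boldsymbol r_j\|^2\le\|\boldsymbol r_j\|^2-\|\boldsymbol r_{j+1}\|^2+C\eta_jo_j.$$
Let $H_j$ be the largest $h_K$ among the elements bisected in step $j$, with $H_j=0$ if there are none. Lemma 3.3 gives $\|z_{j+1}-z_j\|\lesssim\|\boldsymbol r_{j+1}-\boldsymbol r_j\|+H_j\eta_j$. Summation and Young's inequality yield
$$\sum_{j=\ell}^L\delta_j^2\lesssim(1+\varepsilon^{-1})\eta_\ell^2+\sum_{j=\ell}^L(\varepsilon+H_j^2)\eta_j^2.$$
Only finitely many $K\in\mathcal F$ have $h_K^2>\varepsilon$, and each is bisected at most once. The number of steps with $H_j^2>\varepsilon$ is thus bounded in terms of $\varepsilon$ and $\mathcal T_0$. Each of them contributes $\lesssim\eta_\ell^2$ by Proposition 3.4. Rescaling $\varepsilon$ gives (4.1). ∎

### 4.2. Scale invariant regularity

We use the following result of Jerison and Kenig [24, Theorems 1.1 and 1.3], transferred to Sobolev–Slobodeckij spaces by real interpolation in the smoothness index. There is $\varrho_0<2$, depending on $\Omega$, such that for $\varrho_0<\varrho\le2$ and $0<s<1/\varrho$ the Dirichlet problem for the Laplacian with datum in $W^{s-1,\varrho}(\Omega)$ has a unique solution $w\in W^{1+s,\varrho}(\Omega)$, and
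$$\|\nabla w\|_{W^{s,\varrho}(\Omega)}\lesssim\|\Delta w\|_{W^{s-1,\varrho}(\Omega)}.\tag{4.2}$$
Fix $s\in(0,1/2)$ so small that the exponent $\tau<2$ defined by
$$\frac1\tau=\frac12+\frac sd$$
exceeds $\varrho_0$. Then $W^{s,\tau}(\Omega)\subset L^2(\Omega)$, and the $W^{s,\tau}$ seminorm scales like the $L^2$ norm. For $\varrho\in\{\tau,2\}$ the solution in (4.2) is therefore the usual one in $H^1_0(\Omega)$.

For a mesh $\mathcal T$ introduce the two norms
$$\|g\|_{\rm I}:=\|g\|_{W^{s,\tau}(\Omega)},\qquad\|g\|_{\rm II}^2:=\sum_{K\in\mathcal T}\big(\|g\|_K^2+h_K^{2s}|g|_{H^s(K)}^2\big).$$
Let $\Pi$ be the orthogonal projection of $L^2(\Omega)^d$ onto $\nabla H^1_0(\Omega)$.

**Lemma 4.2.** *Let $\|\cdot\|_*$ be either of these norms. Uniformly in $\mathcal T$:*

1. $\|g\|\lesssim\|g\|_*\lesssim\|g\|_{H^1(\Omega)}$.
2. *Multiplication by a function that is Lipschitz on each element of $\mathcal T_0$ is bounded in $\|\cdot\|_*$.*
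3. *For $G\in\mathbb Y_{\mathcal T}$ we have $\|G\|_{\rm I}^\tau\lesssim\sum_{K\in\mathcal T}\|G\|_K^\tau$ and $\|G\|_{\rm II}\lesssim\|G\|$.*
4. *$\Pi$ is bounded in $\|\cdot\|_*$.*

*Proof.* Part 1 follows from the Sobolev embeddings and scaling.

Let $\varrho\in\{\tau,2\}$. For $x\in K$, the integral of $|x-y|^{-d-s\varrho}$ over $y\notin K$ is $\lesssim\mathrm{dist}(x,\partial K)^{-s\varrho}$. Since $s\varrho<1$, Hardy's inequality on each element [22, Section 1.4.4] gives
$$\|g\|_{W^{s,\varrho}(\Omega)}^\varrho\lesssim\sum_{K\in\mathcal T}\Big(|g|_{W^{s,\varrho}(K)}^\varrho+h_K^{-s\varrho}\|g\|_{L^\varrho(K)}^\varrho\Big).\tag{4.3}$$
Part 2 follows from (4.3) on $\mathcal T_0$ for the first norm and is elementwise for the second. Part 3 follows from (4.3), (3.4) and the identity $d-s\tau-d\tau/2=0$. For the first norm, part 4 is (4.2).

It remains to prove part 4 for the second norm. Let $\nabla w=\Pi\boldsymbol g$ with $w\in H^1_0(\Omega)$. For a vertex $b$ of $\mathcal T$, let $\psi_b$ be its hat function, $\omega_b$ the support of $\psi_b$, and $h_b$ the diameter of $\omega_b$. Let $c_b$ be the mean of $w$ on $\omega_b$ if $b$ is interior, and $c_b=0$ otherwise. Then $w_b:=\psi_b(w-c_b)\in H^1_0(\Omega)$ satisfies
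$$-\Delta w_b=-\nabla\cdot\boldsymbol g_b+\varphi_b,\qquad\boldsymbol g_b:=\psi_b\boldsymbol g+(w-c_b)\nabla\psi_b,\qquad\varphi_b:=(\boldsymbol g-\nabla w)\cdot\nabla\psi_b.$$
Put
$$N_b^2:=\|\nabla w\|_{\omega_b}^2+\sum_{K\subset\omega_b}\big(\|\boldsymbol g\|_K^2+h_K^{2s}|\boldsymbol g|_{H^s(K)}^2\big).$$
The Poincaré–Friedrichs inequality on $\omega_b$ and (4.3) give $\|\boldsymbol g_b\|_{H^s(\Omega)}\lesssim h_b^{-s}N_b$. By the Hölder and Sobolev inequalities, $\|v\|_{\omega_b}\lesssim h_b^{1-s}\|v\|_{H^{1-s}(\Omega)}$. Hence
$$\|\varphi_b\|_{H^{s-1}(\Omega)}\lesssim h_b^{1-s}\|\varphi_b\|\lesssim h_b^{-s}N_b.$$
Now (4.2) gives $|\nabla w_b|_{H^s(\Omega)}\lesssim h_b^{-s}N_b$. On an element $K$ the function $w-\sum_{b\in K}w_b$ is affine, so $h_K^s|\nabla w|_{H^s(K)}\lesssim\sum_{b\in K}N_b$. Square, sum over $K$, and use $\|\nabla w\|\le\|\boldsymbol g\|$. ∎

For $\mathcal T\le\mathcal T'$ and $K\in\mathcal T'$, let $n(K)$ be the number of bisections that separate $K$ from its ancestor in $\mathcal T$. The Neumann series in the next proof is a classical device for rough coefficients; compare [5].

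**Proposition 4.3 (Splitting of the local errors).** *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. If $\mathcal T\le\mathcal T'$ are meshes, $G\in\mathbb Y_{\mathcal T}$ and $W=\mathcal L^{-1}G$, then*
$$e^+_{\mathcal T'}(K;W)\le\alpha_K+\alpha'_K\qquad\forall K\in\mathcal T',$$
*with nonnegative numbers satisfying*
$$\|\alpha'\|_{\ell^2}\le\varepsilon\|G\|,\qquad\|\alpha\|_{\ell^\tau}\le C_\varepsilon\Big(\sum_{K\in\mathcal T}\|G\|_K^\tau\Big)^{1/\tau},\qquad\big\|\big(2^{s\,n(K)/d}\alpha_K\big)\big\|_{\ell^2}\le C_\varepsilon\|G\|.\tag{4.4}$$

*Proof.* Write $G=(\boldsymbol g,\zeta)$ and $W=(w,\boldsymbol q)$. Then $\|w\|_{H^1(\Omega)}\lesssim\|G\|$. Choose $\boldsymbol\sigma$ with $\nabla\cdot\boldsymbol\sigma=\zeta-\mu w$ and $\|\boldsymbol\sigma\|_{H^1(\Omega)}\lesssim\|G\|$, for instance the gradient of a Newtonian potential. By (2.2),
$$\Pi(A\nabla w)=\Pi\boldsymbol y,\qquad\boldsymbol y:=\boldsymbol\beta w-\boldsymbol g-\boldsymbol\sigma.$$
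Lemma 4.2 gives $\|\boldsymbol y\|_*\lesssim\|G\|_*$ for both norms.

Let $\lambda$ be an upper bound for the eigenvalues of $A$ and put $S:=\Pi(1-A/\lambda)$. This operator is a strict contraction on $L^2$ and is bounded in both norms $\|\cdot\|_*$. For every $J\ge1$,
$$\nabla w=\lambda^{-1}\sum_{i<J}S^i\Pi\boldsymbol y+S^J\nabla w.$$
Recall that $\boldsymbol q=\boldsymbol\beta w-A\nabla w-\boldsymbol g$ and $\nabla\cdot\boldsymbol q=\zeta-\mu w$. Taking $J$ large, we obtain a splitting
$$(\nabla w,\boldsymbol q,\nabla\cdot\boldsymbol q)=\Xi+\Xi',\qquad\|\Xi'\|\le\varepsilon\|G\|,\qquad\|\Xi\|_*\le C_\varepsilon\|G\|_*,$$
where the last bound holds for both norms at once.

Constant functions are admissible in all three minima that define $e_K(W)$, with constant vectors regarded as gradients in the first. So $e_K(W)\lesssim\hat\alpha_K+\|\Xi'\|_K$, where $\hat\alpha_K:=\min_c\|\Xi-c\|_K$. The scaled Sobolev–Poincaré inequalities give
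$$\hat\alpha_K\lesssim|\Xi|_{W^{s,\tau}(K)},\qquad\hat\alpha_K\lesssim h_K^s|\Xi|_{H^s(K)}.$$
The double integrals that define these seminorms are superadditive over disjoint sets. Therefore
$$\sum_{K\in\mathcal T'}\hat\alpha_K^\tau\lesssim\|\Xi\|_{\rm I}^\tau,\qquad\sum_{K\in\mathcal T'}2^{2s\,n(K)/d}\hat\alpha_K^2\lesssim\|\Xi\|_{\rm II}^2.$$
Apply Lemma 4.2(3) and pass from elements to patches. The patches have bounded overlap. Moreover $|n(K)-n(K')|\lesssim1$ for $K\sim K'$, because the ancestors of $K$ and $K'$ in $\mathcal T$ also touch or coincide. Rescaling $\varepsilon$ gives (4.4). ∎

### 4.3. Linear convergence

**Lemma 4.4 (No stagnation).** *For every $\theta\in(0,1]$ there are $n\in\mathbb N$ and $c>0$ such that*
$$\sum_{j=\ell}^{\ell+2n-1}\delta_j\ge c\,\eta_\ell\qquad\text{for all }\ell\ge0.\tag{4.5}$$

*Proof.* We may assume $\eta_\ell>0$ and, by homogeneity, $\eta_\ell=1$. Let $\Delta$ be the sum in (4.5). The integer $n$ and two parameters $\varepsilon>0$, $\Lambda\ge1$ are fixed at the end. We may assume $\Delta\le\sqrt\theta/32$. For $\ell\le j\le\ell+2n$ we then have
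$$\|R_j-R_\ell\|\le\Delta,\qquad|\eta_j-1|\le2\Delta.$$
For each of the $2n$ steps let $t_j:=\min_{K\in\mathcal M_j}\eta_j(K)>0$. Let $t$ be the $n$th smallest of these numbers. The steps split into $n$ *low* steps with $t_j\le t$ and $n$ *high* steps with $t_j\ge t$. Define
$$\mathcal S:=\{K\in\mathcal T_\ell:\ \|R_\ell\|_K>\Lambda t\}.$$

*Step 1: $\mathcal S$ carries a fixed part of the residual.* Let $j$ be a high step. For $K\in\mathcal M_j$,
$$\eta_j(K)\le\|R_\ell\|_K+\xi_K,\qquad\xi_K:=\|R_j-R_\ell\|_K+\mathrm{osc}_j(K).$$
By Lemma 4.1, $\|\xi\|_{\ell^2(\mathcal M_j)}\le3\Delta$. Let $\mathcal M_j':=\{K\in\mathcal M_j:\|R_\ell\|_K\ge t/2\}$. For $K\in\mathcal M_j\setminus\mathcal M_j'$ we have $\|R_\ell\|_K\le\eta_j(K)/2$, and hence $\eta_j(K)\le2\xi_K$. The bulk criterion gives
$$\sqrt\theta\,(1-2\Delta)\le\eta_j(\mathcal M_j)\le\|R_\ell\|_{\mathcal M_j'}+6\Delta.$$
Thus $\|R_\ell\|_{\mathcal M_j'}^2\ge\theta/2$.

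Suppose $K\in\mathcal M_j'$ lies in $\hat K\in\mathcal T_\ell\setminus\mathcal S$. By (3.4) there is a constant $C_{\rm inv}\ge1$ such that
$$\frac{t^2}4\le\|R_\ell\|_K^2\le C_{\rm inv}\frac{|K|}{|\hat K|}\Lambda^2t^2.$$
So $K$ is at most $\log_2(4C_{\rm inv}\Lambda^2)$ generations below $\hat K$. Every marked element is bisected. Hence almost every point outside $\bigcup\mathcal S$ is covered by at most
$$n_\Lambda:=1+\log_2(4C_{\rm inv}\Lambda^2)$$
of the sets $\mathcal M_j'$. Summing over the high steps gives $n\theta/2\le n\|R_\ell\|_{\mathcal S}^2+n_\Lambda$. Therefore
$$\|R_\ell\|_{\mathcal S}^2\ge\theta/4\qquad\text{if }n\ge4n_\Lambda/\theta.\tag{4.6}$$

*Step 2: the final elements are deeply refined or have small residual.* Put $\mathcal T':=\mathcal T_{\ell+2n}$ and $R':=R_{\ell+2n}$, so that $\|R'\|\le2$. Measure $n(K)$ relative to $\mathcal T_\ell$. Let $K\in\mathcal T'$ have $n(K)<n$. In at least one low step $j$, the element of $\mathcal T_j$ containing $K$ was not marked. Its indicator was then at most $t_j\le t$, so $\|R_j\|_K\le t$. It follows that
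$$\|R'\|_K\le x_K+y_K,\qquad x_K:=\min\{t,\|R'\|_K\},\qquad y_K:=\sum_{i=\ell}^{\ell+2n-1}\|R_{i+1}-R_i\|_K.$$
Minkowski's inequality gives $\|y\|_{\ell^2}\le\Delta$. Let $\tau'>2$ be the exponent conjugate to $\tau$. From $x_K\le t$ and $\|x\|_{\ell^2}\le2$ we get
$$\|x\|_{\ell^{\tau'}}\le2t^{2/\tau-1}.\tag{4.7}$$

*Step 3: duality.* Let $G\in\mathbb Y_{\mathcal T_\ell}$ equal $R_\ell$ on the elements of $\mathcal S$ and zero elsewhere. Then $\|G\|\le1$. Since $\tau<2$, the definition of $\mathcal S$ gives
$$\Big(\sum_{K\in\mathcal T_\ell}\|G\|_K^\tau\Big)^{1/\tau}\le(\Lambda t)^{1-2/\tau}.\tag{4.8}$$
Put $W=\mathcal L^{-1}G$. By (4.6), Lemma 3.2 on $\mathcal T'$, and Proposition 4.3,
$$\frac\theta4\le(R_\ell,G)\le\Delta+|(R',\mathcal LW)|\le\Delta+C_0\sum_{K\in\mathcal T'}\|R'\|_K(\alpha_K+\alpha'_K).$$
We estimate the last sum using (4.4). The terms with $\alpha'_K$ contribute at most $2\varepsilon$. The terms with $\alpha_K$ and $n(K)\ge n$ contribute at most $2C_\varepsilon2^{-sn/d}$. By Step 2, (4.7) and (4.8), the remaining terms contribute at most
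$$\|x\|_{\ell^{\tau'}}\|\alpha\|_{\ell^\tau}+\|y\|_{\ell^2}\|\alpha\|_{\ell^2}\le2C_\varepsilon\Lambda^{1-2/\tau}+C_\varepsilon\Delta.$$
The unknown threshold $t$ has cancelled. Altogether,
$$\frac\theta4\le(1+C_0C_\varepsilon)\Delta+2C_0\big(\varepsilon+C_\varepsilon\Lambda^{1-2/\tau}+C_\varepsilon2^{-sn/d}\big).$$
Choose first $\varepsilon$, then $\Lambda$, and then $n\ge4n_\Lambda/\theta$, so that the last term is at most $\theta/8$. These choices do not depend on $\ell$, and they give $\Delta\ge\theta/(8+8C_0C_\varepsilon)$. ∎

**Theorem 4.5 (Linear convergence).** *Under Assumption 2.1, for (PD) and (LS) and for every $\theta\in(0,1]$, there are $C_{\rm lin}\ge1$ and $q\in(0,1)$ such that*
$$\eta_{\ell+j}\le C_{\rm lin}\,q^j\eta_\ell\qquad\text{for all }\ell,j\ge0.\tag{4.9}$$
*The same estimate, with another constant, holds for the errors $E_\ell$.*

*Proof.* Square (4.5), sum over the starting index, and apply (4.1):
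$$\sum_{j=\ell}^L\eta_j^2\le C\sum_{j=\ell}^{L+2n-1}\delta_j^2\le CC_\varepsilon\eta_\ell^2+C\varepsilon\sum_{j=\ell}^{L+2n-1}\eta_j^2.$$
The terms with $j>L$ are $\lesssim\eta_\ell^2$ by Proposition 3.4. Taking $C\varepsilon=1/2$ and letting $L\to\infty$ gives
$$\Sigma_\ell:=\sum_{j\ge\ell}\eta_j^2\le C'\eta_\ell^2,$$
where we may take $C'>1$. As in [9], this implies $\Sigma_{\ell+1}=\Sigma_\ell-\eta_\ell^2\le(1-1/C')\Sigma_\ell$. Hence $\eta_{\ell+j}^2\le C'(1-1/C')^j\eta_\ell^2$. The statement for the errors follows from (3.11). ∎

### 4.4. Instance optimality

The counting argument does not depend on the particular method, so we state it for general indicators. Let $C_3$ bound the number of elements $K'\sim K$ in any mesh.

**Proposition 4.6.** *Let the nonnegative numbers $(e_K)_{K\in\mathcal F}$ satisfy (3.7). Suppose that on every mesh the indicators satisfy*
$$e(\mathcal T)\le C_1\eta_{\mathcal T},\qquad\eta_{\mathcal T}^2\le C_2\sum_{K\in\mathcal T}\eta_{\mathcal T}(K)\,e^+_{\mathcal T}(K).\tag{4.10}$$
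*Suppose that the adaptive algorithm satisfies (4.9) and that $\theta\le\theta_*:=(4C_1^2C_2^2C_3)^{-1}$. Then there are $c,C>0$ such that $\eta_\ell\le Ce(\mathcal P)$ for every $\ell$ and every partition $\mathcal P$ with*
$$\#\mathcal P-\#\mathcal T_0\le c\,(\#\mathcal T_\ell-\#\mathcal T_0).\tag{4.11}$$

*Proof.* Put $\kappa:=(4C_2\sqrt{C_3})^{-1}$ and choose $m\ge1$ with $C_1C_{\rm lin}q^m\le\kappa$. Set $c:=(2C_{\rm cl}C_3m)^{-1}$ and $C:=C_{\rm lin}/\kappa$. Suppose that (4.11) holds and that $\eta_\ell>Ce(\mathcal P)$. By (4.9), for every $j\le\ell$,
$$\eta_j>0,\qquad e(\mathcal P)\le\kappa\eta_j,\qquad e(\mathcal T_{j+m})\le\kappa\eta_j.$$
Let $\mathcal B\subset\mathcal F$ be the set of simplices that are bisected in the construction of $\mathcal P$. Then $\#\mathcal B=\#\mathcal P-\#\mathcal T_0$. Define
$$\mathcal R_j:=\{K\in\mathcal T_j\cap\mathcal B:\ K\notin\mathcal T_{j+m}\}.$$
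An element of $\mathcal T_j\setminus\mathcal R_j$ either belongs to $\mathcal T_{j+m}$ or is contained in an element of $\mathcal P$. By (3.7),
$$e(\mathcal T_j\setminus\mathcal R_j)\le e(\mathcal T_{j+m})+e(\mathcal P)\le2\kappa\eta_j.$$

Let $\mathcal R_j^+$ consist of the elements of $\mathcal T_j$ that touch an element of $\mathcal R_j$. For $K\notin\mathcal R_j^+$, the quantity $e_j^+(K)$ involves no element of $\mathcal R_j$. Splitting the sum in (4.10) accordingly gives
$$\eta_j^2\le C_2\sqrt{C_3}\,\big(\eta_j(\mathcal R_j^+)\,e(\mathcal T_j)+\eta_j\,e(\mathcal T_j\setminus\mathcal R_j)\big)\le C_1C_2\sqrt{C_3}\,\eta_j(\mathcal R_j^+)\,\eta_j+\tfrac12\eta_j^2.$$
Thus $\eta_j(\mathcal R_j^+)^2\ge\theta_*\eta_j^2\ge\theta\eta_j^2$. Since $\mathcal M_j$ has minimal cardinality,
$$\#\mathcal M_j\le\#\mathcal R_j^+\le C_3\#\mathcal R_j.$$

A simplex can belong to $\mathcal R_j$ only during the last $m$ steps before the algorithm bisects it. Each member of $\mathcal B$ is therefore counted at most $m$ times. By (3.1) and (4.11),
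$$\#\mathcal T_\ell-\#\mathcal T_0\le C_{\rm cl}C_3\sum_{j<\ell}\#\mathcal R_j\le C_{\rm cl}C_3m\,\#\mathcal B\le\tfrac12(\#\mathcal T_\ell-\#\mathcal T_0).$$
This forces $\mathcal T_\ell=\mathcal T_0=\mathcal P$. But then (4.10) gives $\eta_\ell\le C_2\sqrt{C_3}\,e(\mathcal P)\le Ce(\mathcal P)$, a contradiction. ∎

For real $N\ge0$ define the best possible error
$$\mathcal E(N):=\min\{e(\mathcal P):\ \mathcal P\text{ a partition with }\#\mathcal P-\#\mathcal T_0\le N\}.$$
It is a lower bound for the error of every approximation in $\mathbb X_{\mathcal T}$, on every mesh $\mathcal T$ with at most $N$ additional elements.

**Theorem 4.7 (Instance optimality).** *Under Assumption 2.1, for (PD) and (LS), there is $\theta_*>0$, independent of $f$, with the following property. For $0<\theta\le\theta_*$ there are $c,C>0$ such that*
$$E_\ell\le C\,\mathcal E\big(c\,(\#\mathcal T_\ell-\#\mathcal T_0)\big)\qquad\text{for all }\ell\ge0.\tag{4.12}$$
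*If $\mathcal E(N)\le M(N+1)^{-\sigma}$ for some $\sigma>0$ and all $N\ge0$, then*
$$E_\ell\le C_\sigma M\Big(\sum_{j=0}^\ell\#\mathcal T_j\Big)^{-\sigma}.\tag{4.13}$$

*Proof.* Proposition 3.4 gives (4.10), and Theorem 4.5 gives (4.9). So (4.12) follows from Proposition 4.6 and (3.11).

For (4.13) we may assume $\eta_\ell>0$. By (4.12) and (3.11), $\#\mathcal T_j\lesssim(M/\eta_j)^{1/\sigma}$ for $j\le\ell$. By (4.9), the right side is $\lesssim q^{(\ell-j)/\sigma}(M/\eta_\ell)^{1/\sigma}$. Summing the geometric series gives (4.13). ∎

**Remark 4.8.** For (PD) with $\mu=0$, the multiplier may be deleted from (3.6), which leaves just the two residuals used in [7]. Indeed, all terms containing $z_{\mathcal T}$ vanish in the proof of Lemma 3.2, so (3.8) holds with $\|\boldsymbol r_{\mathcal T}\|_K$ on the right. The proof of Lemma 4.4 then applies to $(\boldsymbol r_j,0)$ in place of $R_j$, and the remaining arguments are unchanged.

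**Remark 4.9.** For (LS), Theorem 4.5 cannot hold for all $f\in L^2(\Omega)$. If $\mu=0$, then $\eta_\ell\ge\|f-\pi_\ell f\|$. Only finitely many meshes can be reached in $\ell$ steps, so $\mathcal T_\ell$ is coarser than a mesh that does not depend on $f$. The right side can therefore decay arbitrarily slowly. The method (PD) has no such obstruction, because its data term carries the factor $h_K$.

## 5. The Standard Galerkin Method

Proposition 4.6 also applies to the classical adaptive algorithm of [13]. Let $\boldsymbol\beta=0$, $\mu=0$ and $f\in L^2(\Omega)$, and let $A$ be constant on each element of $\mathcal T_0$. Let $u_{\mathcal T}\in V_{\mathcal T}$ be the Galerkin solution. In this section we use
$$\eta_{\mathcal T}(K)^2:=h_K^2\|f+\nabla\cdot A\nabla u_{\mathcal T}\|_K^2+h_K\|[\![A\nabla u_{\mathcal T}\cdot\boldsymbol n]\!]\|_{\partial K\cap\Omega}^2,$$
$$\mathrm{osc}(K):=h_K\min_{\chi\in\mathbb P_{k-1}}\|f-\chi\|_K,\qquad e_K^2:=\min_{\varphi\in\mathbb P_k}\|\nabla(u-\varphi)\|_K^2+\mathrm{osc}(K)^2,$$
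and we define $\mathcal E(N)$ with these numbers $e_K$.

**Theorem 5.1.** *Let $d\in\{2,3\}$ and $k\ge1$. There is $\theta_*>0$ such that, for $0<\theta\le\theta_*$, the adaptive Galerkin method with these indicators satisfies*
$$\|\nabla(u-u_\ell)\|+\mathrm{osc}(\mathcal T_\ell)\le C\,\mathcal E\big(c\,(\#\mathcal T_\ell-\#\mathcal T_0)\big)\qquad\text{for all }\ell\ge0,$$
*with $c,C>0$ independent of $f$.*

*Proof.* We use two known facts. First, $\eta_{\mathcal T}$ is equivalent to $\|\nabla(u-u_{\mathcal T})\|+\mathrm{osc}(\mathcal T)$ [29, 13]. Second, for every bulk parameter a weighted sum of the squared energy error and $\eta_\ell^2$ contracts in each step [13, Theorem 4.1]. Together they give (4.9) and the first inequality in (4.10). Property (3.7) is clear.

Galerkin orthogonality, elementwise integration by parts, the trace inequality and (3.2) give
$$\|\nabla(u-u_{\mathcal T})\|^2\lesssim a(u-u_{\mathcal T},u-I_{\mathcal T}u)\lesssim\sum_{K\in\mathcal T}\eta_{\mathcal T}(K)\,e^+_{\mathcal T}(K).$$
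Also $\mathrm{osc}(K)\le\min\{\eta_{\mathcal T}(K),e_K\}$, so $\mathrm{osc}(K)^2\le\eta_{\mathcal T}(K)e_K$. This proves the second inequality in (4.10), and Proposition 4.6 applies. ∎

## References

1. J. H. Adler and P. S. Vassilevski, Error analysis for constrained first-order system least-squares finite-element methods, *SIAM J. Sci. Comput.* 36 (2014).
2. M. Berndt, T. A. Manteuffel and S. F. McCormick, Local error estimates and adaptive refinement for first-order system least squares (FOSLS), *Electron. Trans. Numer. Anal.* 6 (1997).
3. A. Bespalov, A. Haberl and D. Praetorius, Adaptive FEM with coarse initial mesh guarantees optimal convergence rates for compactly perturbed elliptic problems, *Comput. Methods Appl. Mech. Engrg.* 317 (2017).
4. P. Binev, W. Dahmen and R. DeVore, Adaptive finite element methods with convergence rates, *Numer. Math.* 97 (2004).
5. A. Bonito, J.-L. Guermond and F. Luddens, Regularity of the Maxwell equations in heterogeneous media and Lipschitz domains, *J. Math. Anal. Appl.* 408 (2013).
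6. P. Bringmann, Review and computational comparison of adaptive least-squares finite element schemes, *Comput. Math. Appl.* 172 (2024).
7. E. Burman and C. He, Primal dual mixed finite element methods for indefinite advection–diffusion equations, arXiv:1811.00825 (2018).
8. Z. Cai, R. Lazarov, T. A. Manteuffel and S. F. McCormick, First-order system least squares for second-order partial differential equations: Part I, *SIAM J. Numer. Anal.* 31 (1994).
9. C. Carstensen, M. Feischl, M. Page and D. Praetorius, Axioms of adaptivity, *Comput. Math. Appl.* 67 (2014).
10. C. Carstensen and R. Ma, Collective marking for arbitrary order adaptive least-squares finite element methods with optimal rates, *Comput. Math. Appl.* 95 (2021).
11. C. Carstensen and E.-J. Park, Convergence and optimality of adaptive least squares finite element methods, *SIAM J. Numer. Anal.* 53 (2015).
12. C. Carstensen, E.-J. Park and P. Bringmann, Convergence of natural adaptive least squares finite element methods, *Numer. Math.* 136 (2017).
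13. J. M. Cascón, C. Kreuzer, R. H. Nochetto and K. G. Siebert, Quasi-optimal convergence rate for an adaptive finite element method, *SIAM J. Numer. Anal.* 46 (2008).
14. A. Cohen, W. Dahmen and R. DeVore, Adaptive wavelet methods for elliptic operator equations: convergence rates, *Math. Comp.* 70 (2001).
15. L. Diening, C. Kreuzer and R. Stevenson, Instance optimality of the adaptive maximum strategy, *Found. Comput. Math.* 16 (2016).
16. W. Dörfler, A convergent adaptive algorithm for Poisson's equation, *SIAM J. Numer. Anal.* 33 (1996).
17. A. Ern, T. Gudi, I. Smears and M. Vohralík, Equivalence of local- and global-best approximations, a simple stable local commuting projector, and optimal hp approximation estimates in H(div), *IMA J. Numer. Anal.* 42 (2022).
18. M. Feischl, Inf-sup stability implies quasi-orthogonality, *Math. Comp.* 91 (2022).
19. T. Führer, P. Hilbert, A. Miraçi and D. Praetorius, Adaptive finite element methods with optimally preconditioned GMRES guarantee optimal complexity, arXiv:2604.17947 (2026).
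20. T. Führer and D. Praetorius, A short note on plain convergence of adaptive least-squares finite element methods, *Comput. Math. Appl.* 80 (2020).
21. G. Gantner and R. Stevenson, Further results on a space-time FOSLS formulation of parabolic PDEs, *ESAIM Math. Model. Numer. Anal.* 55 (2021).
22. P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.
23. M. Innerberger and D. Praetorius, Instance-optimal goal-oriented adaptivity, *Comput. Methods Appl. Math.* 21 (2021).
24. D. Jerison and C. E. Kenig, The inhomogeneous Dirichlet problem in Lipschitz domains, *J. Funct. Anal.* 130 (1995).
25. C. Kreuzer and M. Schedensack, Instance optimal Crouzeix–Raviart adaptive finite element methods for the Poisson and Stokes problems, *IMA J. Numer. Anal.* 36 (2016).
26. R. Stevenson, Optimality of a standard adaptive finite element method, *Found. Comput. Math.* 7 (2007).
27. R. Stevenson, The completion of locally refined simplicial partitions created by bisection, *Math. Comp.* 77 (2008).
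28. A. Veeser, Approximating gradients with continuous piecewise polynomial functions, *Found. Comput. Math.* 16 (2016).
29. R. Verfürth, *A Posteriori Error Estimation Techniques for Finite Element Methods*, Oxford University Press, 2013.
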